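\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\gk}{\widehat{\fg}_\kappa}
\newcommand{\gt}{\widehat{\fg}^{\,\theta}}
\newcommand{\lh}{\widehat{\fl}}
\newcommand{\Uk}{\widetilde{U}_\kappa}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hF}{\widehat{\cF}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}
\newcommand{\on}{\operatorname}
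\newcommand{\Ann}{\on{Ann}}
\newcommand{\Wak}{\on{Wak}}
\newcommand{\Out}{\on{Out}}
\newcommand{\Prim}{\on{Prim}}
\newcommand{\ch}{\on{ch}}
\newcommand{\ad}{\on{ad}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{pro}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{re}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Primitive ideals for affine Lie algebras]{Primitive ideals for affine Lie algebras and ramified Wakimoto modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every noncritical level the completed enveloping algebra of an affine Lie algebra has only finitely many primitive ideals. No hypothesis is placed on the weights or the ramification of the simple modules. Each primitive ideal comes from a highest weight module for a twisted Levi subalgebra, through a free field construction which needs no parabolic subalgebra defined over Laurent series. We show that the resulting annihilator is constant on Kazhdan--Lusztig left cells and under deformations of the irregular singularity, including ones which lower the order of the pole. For unramified singularities we deduce the analogue of Duflo's theorem.
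\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} The simple modules of a semisimple Lie algebra are far too numerous to list, but their annihilators are well understood. A primitive ideal has an infinitesimal character. The ideals with a given infinitesimal character are annihilators of simple highest weight modules, and they form a finite set described by left cells \cite{Du}, \cite{Jo}, \cite{Vo}, \cite{KL}. This was among the first applications of Harish-Chandra bimodules.

I. Frenkel and Malikov began the search for an affine version of this theory. They described the ideals of the affine vertex algebra at suitable positive levels, and raised the problem of defining affine Harish-Chandra bimodules \cite{FM}. Campbell and Dhillon constructed such bimodules in \cite{CD}. As the center is trivial at a noncritical level, they replace infinitesimal characters by blocks defined through the categorical action of the loop group. These blocks account for tamely ramified modules only. The size of the primitive spectrum is a separate question, on which the trivial center gives no information.

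\subsection{} We show here that the primitive spectrum is finite. The proof attaches to every simple module a formal type, as for a connection on the punctured disk, realizes the modules of that type by free fields, and then shows that their annihilators forget all but a finite amount of the data.

\subsection{The primitive spectrum}

\subsubsection{} Let $\fg$ be a complex simple Lie algebra, and $\gk$ the affine Lie algebra at level $\kappa$. Write $U_\kappa$ for its enveloping algebra with the central element set equal to one. The algebra acting on smooth modules is the completion
\[
\Uk := \varprojlim_n U_\kappa / U_\kappa \cdot z^n \fg[[z]].
\]
A \emph{primitive ideal} is the annihilator in $\Uk$ of a simple smooth $\gk$-module.

The completion is essential. At a nonzero level the enveloping algebra of the polynomial affine algebra is simple, by a theorem of Biswal--Sierra \cite{BS}. The relations which hold in integrable or admissible modules are modes of composite fields, and so are infinite sums.

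\begin{theo}\label{t:main} If $\kappa$ is not the critical level, then $\Uk$ has only finitely many primitive ideals.
\end{theo}

\begin{re} The statement is false for $U(\fg)$, and false at the critical level, since in both cases there is a large center. At a noncritical level the simple modules still have continuous invariants, namely highest weights modulo the affine Weyl group, and polar parts of arbitrarily high order. The theorem says that two-sided ideals detect neither. In particular the blocks of \cite{CD}, and their versions for nonintegral weights, could not all have been defined by means of primitive ideals.
\end{re}

\begin{re} Conjectures relating simple affine vertex algebras to cells have been formulated by Shan--Yan--Zhao \cite{SYZ}. Primitive ideals of $\Uk$ are finer than ideals of the vertex algebra. For instance, the simple integrable modules of a given level have the same annihilator in the vertex algebra, but distinct annihilators in $\Uk$.
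\end{re}

\subsection{Theorem \ref{t:main} via ramified Wakimoto modules}

\subsubsection{} A \emph{type} $\psi$ consists of a chain of twisted Levi subalgebras of $\fg\lp z\rp$, a decreasing sequence of positive rational slopes, and a leading coefficient for each slope, cf. Definition \ref{d:type}. The last member of the chain gives a twisted affine Lie algebra $\lh$, at a shifted level. We call $\psi$ \emph{unramified} if this last member is split over $\CC\lp z\rp$.

For an unramified type, the Wakimoto construction of Feigin--Frenkel turns $\lh$-modules into $\gk$-modules. For a ramified type, the parabolic subalgebra which it requires exists only on a cover of the disk. We show that after a completion the construction nonetheless descends. This attaches to a simple highest weight $\lh$-module $L(\nu)$ a simple $\gk$-module, which we call a \emph{ramified Wakimoto module}. Write $I_\psi(\nu)$ for its annihilator. Theorem \ref{t:main} follows from the next statement.

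\begin{theo}\label{t:list} Let $\kappa$ be noncritical.
\begin{enumerate}
\item For each type $\psi$, the ideal $I_\psi(\nu)$ takes only finitely many values as $\nu$ varies.
\item There is a finite set of types such that every primitive ideal of $\Uk$ is $I_\psi(\nu)$ for some $\psi$ in this set and some $\nu$.
\end{enumerate}
\end{theo}

We also obtain the following form of Duflo's theorem.

\begin{theo}\label{t:duflo} Let $\kappa$ be noncritical. If a simple smooth module contains an unramified type, then its annihilator is that of a simple highest weight module. This applies in particular to every simple module with a nonzero vector killed by $z\fg[[z]]$.
\end{theo}

\begin{re} Two natural statements are not proved here. We do not show that the conclusion of Theorem \ref{t:duflo} holds for ramified types, and we do not determine all coincidences among the ideals in Theorem \ref{t:list}.
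\end{re}

\subsection{Theorem \ref{t:list} via turning points}

\subsubsection{} Part (1) rests on a tension between two facts. The set of weights $\nu$ with $I \subset I_\psi(\nu)$ is Zariski closed, and the characters of the corresponding modules span a representation of the affine Weyl group. Translations are Zariski dense, which removes the continuous parameters. What remains is controlled by left cells.

\subsubsection{} There are two difficulties in part (2). First, a simple smooth module need not contain any type. Already for the Heisenberg algebra, the positive modes can act without eigenvectors. We produce eigenvectors by extending scalars and taking local cohomology. This destroys simplicity, but the derivations of the new field retain enough of it.

Second, the slopes are unbounded, and no family of types connects different slopes. We instead multiply a leading term by $(1 - \epsilon^m/z)^2$, for a suitable integer $m$. At $\epsilon = 0$ the order of the pole drops, as a double zero of the leading term reaches the origin. The descended free field formulas are singular at such a zero, just as WKB expansions are singular at a turning point. However, near the zero the cover is trivial, and there the original formulas of Feigin--Frenkel are regular. Gluing the two gives a family of modules which is polynomial in $\epsilon$. It is formally trivial at every point, so the annihilator is constant along it. This step, Theorem \ref{t:turn}, is the heart of the paper.

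\begin{re} Our types, and the argument for their existence, are modeled on the $p$-adic theory of Moy--Prasad, Yu, Kim and Fintzen \cite{MP}, \cite{Yu}, \cite{Kim}, \cite{Fi}. A categorical form of its first step is due to Yang \cite{Ya}. Unramified irregular Wakimoto modules were studied by Fedorov \cite{Fe}, and related induced modules in \cite{FR}, \cite{FGXZ}. Szczesny constructed Wakimoto modules twisted by an automorphism which preserves a Borel subalgebra \cite{Sz}. The idea of using free fields on a branched cover also appears, for Virasoro conformal blocks, in work of Hao--Neitzke \cite{HN}. The use of cells in Section \ref{s:fixed} follows Joseph and Vogan.
\end{re}

\subsection{Organization of the paper} Section \ref{s:prelim} fixes notation. Section \ref{s:wak} constructs the ramified Wakimoto modules, and Section \ref{s:fixed} studies their annihilators for a fixed type. Section \ref{s:exist} shows that every primitive ideal arises from a type. Section \ref{s:vary} compares different types, and Section \ref{s:proofs} deduces the theorems above.

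\section{Preliminaries and notation}\label{s:prelim}

\subsection{Affine Lie algebras}

\subsubsection{} Let $G$ be the simply connected group with Lie algebra $\fg$. A level is an invariant form $\kappa$, and $\kappa_c$ is minus one half of the Killing form. We always assume $\kappa \neq \kappa_c$. We call $\kappa$ \emph{positive} if $\kappa - \kappa_c$ is a positive rational multiple of the Killing form. Orthogonal complements and duals are taken using the Killing form. All modules are smooth, and the central element acts by one.

A Levi subalgebra $\fl$ of $\fg$ is always given the level $\kappa_\fl$ whose difference from the critical level of $\fl$ is the restriction of $\kappa - \kappa_c$. We write $V(\fl)$ for the universal affine vertex algebra at this level. It has a Sugawara conformal vector.

We will need to extend scalars. Unless stated otherwise, we work over an algebraically closed extension $k$ of $\CC$ which is abstractly isomorphic to $\CC$.

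\subsubsection{} Let $\theta$ be an inner automorphism of $\fg$ with $\theta^m = 1$. We enlarge $m$ whenever convenient. Put $z = s^m$, and let $\Gamma$ be the cyclic group of order $m$, whose generator acts on $\fg$ by $\theta$ and on $s$ by $e^{-2\pi i/m}$. The twisted affine algebra $\gt$ is the central extension of $\fg\lp s\rp^\Gamma$ with bracket
\[
[xz^i, yz^j] = [x,y]z^{i+j} + i\,\delta_{i+j,0}\,\kappa(x,y).
\]
For a $\theta$-stable subspace $\fq$ of $\fg$, we write $\fq_j$ for the part of $\fq\lp s\rp^\Gamma$ of degree $j$ in $z$, and use $\fq_{>j}$, $\fq_{\geqslant j}$ similarly. For a $\theta$-stable Levi subalgebra $\fl$, we write $\lh$ for its twisted affine algebra at level $\kappa_\fl$.

Let $h \in \fg_0$ be semisimple with rational eigenvalues. Adding $h$-weights to degrees, and shifting $\fg_0$ by the character $\kappa(h,-)$, identifies $\gt$ with the algebra attached to $\theta e^{2\pi i h}$. We call this \emph{regrading} by $h$. In particular $\gt \simeq \gk$. A \emph{presentation} is an isomorphism $\gt \simeq \gk$ which fixes the central element and is $k\lp z\rp$-linear modulo it.

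\begin{lem}\label{l:pres} Twisting by an element of $G(k\lp z\rp)$ does not change the annihilator of a module. Hence a $\gt$-module determines only finitely many ideals of $\Uk$, as the presentation varies.
\end{lem}

\begin{proof} The group is generated by the elements $g_t = \exp(t \ad x)$, where $x$ is a root vector times a Laurent series. Let $u$ annihilate a module containing a vector $v$. By smoothness $g_t(u)v$ is a polynomial in $t$, and its coefficients $(\ad x)^j(u)v/j!$ vanish. For the second assertion, the image of $G(k\lp z\rp)$ has finite index in $\on{Aut}(\fg)(k\lp z\rp)$, because $k\lp z\rp^\times$ is finite modulo $n$-th powers for every $n$.
\end{proof}

Note that the cosets appearing in the proof have representatives defined over $\CC$.

\subsection{Types}

\begin{defn}\label{d:type} A \emph{type} $\psi$ for $\gt$ consists of $\theta$-stable Levi subalgebras and rational numbers
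\[
\fg = \fl^0 \supset \fl^1 \supset \cdots \supset \fl^p = \fl, \qquad r_1 > \cdots > r_p > 0,
\]
and a character $X_i$ of each $\fl^i$, $i \geqslant 1$, extended by zero on the orthogonal complement. Writing $\fq^i$ for the orthogonal complement of $\fl^i$ in $\fl^{i-1}$, we require that $X_i z^{-r_i}$ be $\Gamma$-invariant, and that the form $X_i([-,-])$ be nondegenerate on $\fq^i$.
\end{defn}

We allow $p = 0$, and put $r_{p+1} = 0$. We also allow $\fq^i = 0$, and then call the step \emph{central}. The type is \emph{unramified} if $\theta$ acts trivially on the center of $\fl$. In the introduction, types are understood to come with a presentation.

\subsubsection{} Attached to $\psi$ are the subalgebras
\[
\fk^+ = \fl_{>0} + \sum_i \fq^i_{> r_i/2}, \qquad \fk = \fl_{\geqslant 0} + \sum_i \fq^i_{\geqslant r_i/2}.
\]
We again write $\psi$ for the functional on $\fg_{>0}$ which is $X_i$ in degree $r_i$ and zero in all other degrees. It vanishes on $[\fk, \fk^+]$. A \emph{$\psi$-vector} is a vector on which $\fk^+$ acts by $\psi$, and a module \emph{contains} $\psi$ if it has a nonzero $\psi$-vector. Let $\Prim(\psi)$ be the set of annihilators of simple modules containing $\psi$.

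We fix a Cartan subalgebra $\fs$ of $\fl_0$. Regrading by a rational element of $\fs$ takes $\psi$ to another type, with the same Levi subalgebras, slopes and characters.

\subsection{Vertex algebras with coefficients}

\subsubsection{} Let $R$ be a commutative $k[s^{\pm 1}]$-algebra, with an action of $\Gamma$ and a commuting derivation $\partial$ extending $d/dz$. For a vertex algebra $V$ with an action of $\Gamma$, let $V_R$ be the tensor product of vertex algebras $V \otimes R$. Thus
\[
(af)_{(n)}(bg) = \sum_{j \geqslant 0} (a_{(n+j)}b)\, \frac{\partial^j f}{j!}\, g, \qquad a, b \in V, \quad f, g \in R.
\]
If $T$ is the translation operator of $V$, that of $V_R$ is $T + \partial$. Homomorphisms and derivations of such algebras are always $R$-linear, and \emph{equivariant} means $\Gamma$-equivariant.

Suppose $R = B\lp s\rp$ for a commutative $k$-algebra $B$. Then a twisted $V$-module over $B$ is a twisted $V_R$-module, via $Y(af, z) = f\, Y(a,z)$. Twisted $V(\fl)$-modules are the same as $\lh$-modules. We refer to \cite{Li} for twisted modules, and omit the word `twisted' from now on.

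\section{Ramified Wakimoto modules}\label{s:wak}

In this section we construct the functor from $\lh$-modules to $\gt$-modules. The constructions work over any extension of $\CC$ over which the Levi subalgebras involved are split.

\subsection{Free fields}\label{ss:free}

\subsubsection{} We first treat one step of a type. Denote its two Levi subalgebras by $\fm \supset \fl$, the complement by $\fq$, the character by $X$ and the slope by $r$.

Let $\cA$ be the $\beta\gamma$-system generated by fields $\phi_q$, for $q \in \fq$, with $(\phi_q)_{(0)}\phi_{q'} = X([q,q'])$. For $y \in \fl$, let $J(y) \in \cA$ be the quadratic element with $J(y)_{(0)}\phi_q = \phi_{[y,q]}$. Put
\[
\cF = \cA \otimes V(\fl),
\]
and write $b_y$ for the currents of the second factor. We give $\phi_q$ conformal weight $1/2$, and index modes by $\phi(z) = \sum \phi_j z^{-j-1/2}$ and $b(z) = \sum b_j z^{-j-1}$.

Let $\lambda = z^{-(r+1)/2}u$, where $u$ is a $\Gamma$-invariant unit of $R$. Define a linear map $\pi^0: \fm \to \cF_R$ by
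\begin{equation}\label{e:model}
\pi^0(y) = \lambda^2 X(y) + b_y + J(y), \qquad \pi^0(q) = \lambda \phi_q \qquad (y \in \fl,\ q \in \fq).
\end{equation}
We let $\Gamma$ act on $\cA$ in the unique way which makes $\pi^0$ equivariant.

\begin{lem}\label{l:ff} There is a homomorphism $\pi^{\on{FF}}: V(\fm)_R \to \cF_R$ which agrees with $\pi^0$ on $\fl$, and satisfies
\[
\lambda^{-1}\pi^{\on{FF}}(q) = \phi_q + \sum_{n \geqslant 1} \lambda^{-n} a_n(q), \qquad q \in \fq.
\]
The sum is finite, and $a_n(q)$ is a universal differential polynomial in $\partial\lambda/\lambda$ with coefficients in $\cF$. It has total weight $(n+1)/2$, where $\partial$ has weight one. Each of its terms contains at most one current $b$, and none if $n = 1$.
\end{lem}

\begin{proof} Choose a parabolic subalgebra $\fl + \fu$ of $\fm$. Let $\gamma$ denote exponential coordinates on the big cell of the flag variety, and $\beta$ their conjugate fields. By Feigin--Frenkel \cite{FF}, \cite[Section 6.3]{Fr}, there is a homomorphism from $V(\fm)$ to the tensor product of this $\beta\gamma$-system with $V(\fl)$, of the form
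\begin{equation}\label{e:ff}
x \mapsto \sum P(\gamma)\beta + \sum P'(\gamma) b + \sum P''(\gamma) T\gamma.
\end{equation}
Here the first two sums are the usual first order differential operator by which $x$ acts on the big cell, with coefficients in $\fl$. It is equivariant for the Levi subgroup. By considering weights for the center of $\fl$, we see that $y \in \fl$ goes to $b_y$ plus a quadratic term.

Compose \eqref{e:ff} with the automorphism $\tau_\lambda: \beta \mapsto \lambda\beta$, $\gamma \mapsto \lambda^{-1}\gamma$. This adds to the quadratic term a multiple of $\on{tr}_\fu(y)\,\partial\lambda/\lambda$. Then compose with the automorphism which shifts $b_y$ so as to cancel this, and to add $\lambda^2 X(y)$.

After division by $\lambda$, the monomials $\gamma^j\beta$, $\gamma^j b$ and $\gamma^{j-1}T\gamma$ contribute to $a_j$, $a_{j+1}$ and $a_{j+1}$ respectively. The shift of $b$ in $\gamma^j b$ by $\lambda^2 X$ contributes to $a_{j-1}$. For $q \in \fq$, the monomial $\gamma^j b$ occurs only with $j \geqslant 1$. This gives the claims about $a_n$, and shows that $a_0(q)$ is linear in $\beta$ and $\gamma$. Taking $\lambda$ to be a constant indeterminate and comparing top powers in the relations of $V(\fm)$, we find that the $a_0(q)$ satisfy the relations of the $\phi_q$. They therefore identify the $\beta\gamma$-system with $\cA$, and the quadratic term with $J(y)$.
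\end{proof}

\subsection{Descent}

\subsubsection{}\label{sss:deg} The homomorphism $\pi^{\on{FF}}$ is in general not equivariant, since $\theta$ need not preserve $\fu$. We correct this in a completion.

Suppose $R$ has a separated, exhaustive, $\Gamma$-stable decreasing algebra filtration indexed by $\frac{1}{m}\ZZ$. Write $\deg f$ for the last step containing $f$. Suppose that multiplication by $s^{\pm 1}$ shifts degrees by $\pm 1/m$, and that $\partial$ lowers them by at most a rational number $\sigma \geqslant 1$. The basic example is $B\lp s\rp$ with the order of vanishing in $z$.

Fix a rational number $c > 0$. For a PBW monomial $a$ in $\cF$ of conformal weight $n$ which contains $\ell$ currents, and $f \in R$, set
\[
\deg(af) = \deg f - \sigma n - c\,\ell.
\]
The degree of a general element is the least degree of its terms. Then
\begin{equation}\label{e:mult}
\deg (a_{(n)}a') \geqslant \deg a + \deg a' + \sigma(n+1).
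\end{equation}
We call this the $(\sigma,c)$-filtration, and write $\hF_R$ for the completion. An operator has degree $\geqslant \delta$ if it raises degrees by at least $\delta$.

\begin{defn} Let $f_i$ be a basis of $\Gamma$-eigenvectors for the generators $\phi_q$, $b_y$ of $\cF$. A \emph{model} is an equivariant $R$-linear map $\pi^0: \fm_R \oplus R \to \cF_R$, equal to the identity on $R$, together with $\Gamma$-eigenvectors $x_i \in \fm_R \oplus R$ lifting an $R$-basis of $\fm_R$, such that $\deg(\pi^0(x_i) - f_i) > \deg f_i$. For $\delta > 0$, a homomorphism $\pi: V(\fm)_R \to \hF_R$ is \emph{$\delta$-close} to the model if
\[
\deg(\pi(x_i) - \pi^0(x_i)) \geqslant \deg f_i + \delta \qquad \text{for all } i.
\]
It is \emph{close} to the model if this holds for some $\delta > 0$.
\end{defn}

\begin{lem}\label{l:descent} Let $\pi$ be $\delta$-close to a model. Then $\pi$ is injective with dense image. Moreover, there is an automorphism $g$ of $\hF_R$, with $g - 1$ of degree $\geqslant \delta$, such that $g\pi$ is equivariant. If $\pi = \pi^0$ on $\fl$, we may arrange that $g\pi = \pi^0$ on $\fl$.
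\end{lem}

\begin{proof} The PBW monomials in the $x_i$ form an $R$-basis of $V(\fm)_R$. By \eqref{e:mult}, $\pi$ sends each to the same monomial in the $f_i$ plus terms of higher degree. This proves the first assertion.

If $\pi'$ is also $\delta$-close, the same comparison gives $\deg(\pi'(a) - \pi(a)) \geqslant \deg \pi(a) + \delta$ for all $a$. So the $\delta$-close homomorphisms form a torsor under the group of automorphisms $g$ with $g-1$ of degree $\geqslant \delta$. By taking logarithms, this group has a complete filtration whose quotients are vector spaces over $\mathbb{Q}$. The finite group $\Gamma$ acts compatibly on the group and the torsor. Its first cohomology in each quotient vanishes, so it has a fixed point. For the last assertion, use instead the subgroup fixing $\pi^0(\fl)$.
\end{proof}

\subsection{Bounded modules}

\subsubsection{} Let $R = B\lp s\rp$. A vector $v$ in an $\cF$-module is \emph{$d$-bounded} if $Y(a,z)v$ has order at least $\deg a - d$ in $z$, for all $a \in \cF_R$. A module is \emph{bounded} if each of its vectors is $d$-bounded for some $d$. By \eqref{e:mult} and the commutator formula, the vectors with this property in any module form a submodule.

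On a bounded module, the fields and the identities between them extend to $\hF_R$ by continuity. So an equivariant homomorphism $\pi: V(\fm)_R \to \hF_R$ gives a functor $\pi^*$ from bounded $\cF$-modules to $\widehat{\fm}$-modules.

Suppose that $\pi$ is close to a model. Pull back the filtration to $V(\fm)_R$, and define bounded $\widehat{\fm}$-modules in the same way. By Lemma \ref{l:descent} the two algebras have the same completion. Hence $\pi^*$ is an equivalence between the two categories of bounded modules. It preserves underlying vector spaces and submodules.

\begin{lem}\label{l:bounded} If $Y(f_i,z)v$ has order at least $\deg f_i$ for every $i$, then $v$ is $0$-bounded. The same holds for $\widehat{\fm}$-modules, with $x_i$ in place of $f_i$.
\end{lem}

\begin{proof} Let $f$ be a generator and $a$ a monomial. Choose an index $n \leqslant -\deg f$ of a mode of $f$ such that $f_{(n')}v = 0$ for all $n' \geqslant n$. The Borcherds identity gives
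\[
\sum_{j \geqslant 0} \binom{n}{j} z^{-j}\, Y(f_{(l+j)}a, z)v = \sum_{j \geqslant 0} (-1)^j \binom{l}{j} z^{j-n} f_{(n+l-j)} Y(a,z)v.
\]
We prove the bound for $f_{(l)}a$, with $l \leqslant -1$, by induction on the length of $a$, and then by descending induction on $l$. The right side has order at least $\deg f + \deg a$. The terms on the left with $j > 0$ have order at least $\deg f + \deg a + \sigma(l+1)$, by induction and \eqref{e:mult}. Hence so does the term with $j = 0$.
\end{proof}

\subsection{The functor}\label{ss:functor}

\subsubsection{}\label{sss:real} Take $\sigma = 1$, $0 < c < r$, and $u \in B[[z]]^\times$. Then \eqref{e:model} is a model, with the elements $\lambda^{-1}q$ and $y - \lambda^2X(y)$ as the $x_i$. A \emph{realization} is an equivariant homomorphism $\pi: V(\fm)_R \to \hF_R$ with
\begin{equation}\label{e:real}
\deg(\lambda^{-1}\pi(q) - \phi_q) > -\tfrac{1}{2}, \qquad \deg(\pi(y) - \pi^0(y)) > -1.
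\end{equation}
Realizations exist. Indeed, in Lemma \ref{l:ff} the term $\lambda^{-1}a_1$ has degree at least $-1/2 + r/2$, and the later terms have degree at least $-1/2 + r - c$. So Lemma \ref{l:descent} applies to $\pi^{\on{FF}}$.

By Lemma \ref{l:bounded}, a realization matches the following two conditions on a vector $v$.
\begin{itemize}
\item The modes $\phi_j$ with $j > 0$, and $b_j$ with $j > c$, kill $v$.
\item The space $\fq_{>r/2}$, and the modes of $y(z) - \lambda^2X(y)$ of degree $> c$, kill $v$.
\end{itemize}
On such a vector the positive modes of $J(y)$ vanish. By \eqref{e:real}, the actions of $\fl_{\geqslant 0}$ and $\fq_{r/2}$ on it are given exactly by the model \eqref{e:model}.

\subsubsection{} Now let $\psi$ be a type. For each step choose a realization, with $u = 1$ and a constant $c_i > 0$ satisfying $r_{i+1} \leqslant c_i < r_i$. Put
\[
\cF_\psi = \cA_1 \otimes \cdots \otimes \cA_p \otimes V(\fl).
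\]
A \emph{vacuum vector} in an $\cF_\psi$-module is a vector killed by all positive modes of the generators. We pull back along the $p$-th realization, then along the $(p-1)$-st, and so on. At each stage the remaining $\beta\gamma$-systems act by endomorphisms. Call the composite functor $\Wak$. Applying Section \ref{sss:real} at each step, we obtain the following.

\begin{theo}\label{t:wak} The functor $\Wak$ is an equivalence from $\cF_\psi$-modules generated by vacuum vectors to $\gt$-modules generated by $\psi$-vectors, and extends to their subquotients. It preserves underlying vector spaces and submodules, and identifies vacuum vectors with $\psi$-vectors. On these vectors,
\begin{equation}\label{e:top}
qz^{r_i/2} = (\phi_q)_0 \quad \text{on } \fq^i_{r_i/2}, \qquad y = (b_y)_0 + J(y)_0 \quad \text{on } \fl_0,
\end{equation}
where $J$ denotes the sum of the quadratic elements for all the steps.
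\end{theo}

\begin{re}\label{r:unit} Suppose that at step $i$ we use $u = z - 1$ instead, and that $r_i - 2 > c_i$. Then the theorem holds, up to a sign in the first formula of \eqref{e:top}, for the type obtained from $\psi$ by inserting central steps with characters $-2X_i$ and $X_i$, of slopes $r_i - 1$ and $r_i - 2$.
\end{re}

\section{Annihilators I: a fixed type}\label{s:fixed}

In this section we fix a type $\psi$, and prove that $\Prim(\psi)$ is finite.

\subsection{Families}

\subsubsection{}\label{sss:fam} We will often use the following observation. Let $N$ be a module with a commuting right action of an algebra $B$, over which it is free, and let $E$ be a $B$-module. An operator kills $N \otimes_B E$ if and only if its matrix entries lie in $\Ann E$. Two cases will be important.
\begin{enumerate}
\item If $B$ is a Weyl algebra, then $N \otimes_B E$ has the same annihilator for all $E \neq 0$.
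\item If $B$ is a finitely generated commutative domain, then $\Ann N$ is the intersection of the annihilators of the closed fibres. It is also the intersection of the annihilators of the infinitesimal neighborhoods of any one closed fibre.
\end{enumerate}
The functors of Section \ref{s:wak} do not change underlying spaces, and so commute with $- \otimes_B E$.

\subsubsection{}\label{sss:top} Let $Z$ be the algebra of zero modes of $\cF_\psi$. It is the tensor product of a Weyl algebra and $U(\fl_0)$. A $Z$-module $E$ induces a graded $\cF_\psi$-module
\[
\sM(E) = \bigoplus_{d \geqslant 0} F_d \otimes E,
\]
where $F_d$ is a finite dimensional $\fl_0$-module. Let $\sL(E)$ be its quotient by the largest graded submodule lying in positive degrees. The vacuum vectors of $\sL(E)$ are exactly $E$, and every nonzero submodule meets $E$.

An element $u$ of the completed enveloping algebra kills $\Wak \sL(E)$ if and only if the degree zero component of $aum$ lies in $\Ann E$, for all $m \in \sM(Z)$ and all products $a$ of modes of $\cF_\psi$. Hence $\Ann \Wak \sL(E)$ depends only on $\Ann E$, and this dependence preserves intersections.

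\subsection{Recurrent modules}

\subsubsection{} A quotient of $\sM(E)$ need not be graded, since $L_0$ need not act locally finitely on $E$. The following weak form of simplicity rules this out.

\begin{defn} A module $N$ is \emph{recurrent} if, for every nonzero submodule $N'$, it has an exhaustive increasing filtration whose layers are subquotients of direct sums of copies of $N'$.
\end{defn}

Simple modules are recurrent, as are submodules of recurrent modules. The next proposition holds over any field as in Section \ref{s:wak}.

\begin{pro}\label{p:graded} A recurrent $\cF_\psi$-module $N$ generated by a vacuum vector $v$ is isomorphic to $\sL(Zv)$.
\end{pro}

\begin{proof} Put $E = Zv$, and let $\mathfrak{Z}$ be the center of $U(\fl_0)$. On vacuum vectors $L_0$ acts by an element $C \in \mathfrak{Z}$. As a function on $\fs^*$, it is quadratic, with leading term a nonzero multiple of the form dual to the Killing form. Let $Y \subset \fs^*$ be the zero set, over an algebraic closure, of the annihilator of $v$ in $\mathfrak{Z}$.

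Suppose that the kernel of $\sM(E) \to \sL(E)$ has nonzero image in $N$. By recurrence, the Noetherian $\mathfrak{Z}[L_0]$-module $\mathfrak{Z}v$ has a finite filtration by subquotients of finite sums of the modules $F_d \otimes E$ with $d > 0$. By Kostant's theorem on tensor products, cf. \cite[Section 2]{BG}, the support of $F_d \otimes E$ consists of pairs
\[
(\nu + \eta,\ C(\nu) + d), \qquad \nu \in Y, \quad \eta \text{ a weight of } F_d,
\]
up to the Weyl group of $\fl_0$. On the other hand, $L_0 = C$ on $\mathfrak{Z}v$.

So, for each component $Y_1$ of $Y$ of maximal dimension, there are another such component $Y_2$ and a map $\tau(\nu) = w(\nu + \eta)$ with $\tau Y_2 = Y_1$ and $C \circ \tau = C + d$ on $Y_2$, where $d > 0$. Composing these maps around a cycle and taking a power, we get a translation by a rational weight $\eta_0$ which preserves some component and increases $C$ on it by a constant $d_0 > 0$. Then $C(\nu + j\eta_0)$ is linear in $j$, so $\eta_0$ is isotropic. The Killing form is definite on rational weights. Hence $\eta_0 = 0$ and $d_0 = 0$, a contradiction.

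Thus $N$ is a quotient of $\sL(E)$ by a submodule which meets $E$ trivially, and which is therefore zero.
\end{proof}

\begin{cor}\label{c:simple} A simple module containing $\psi$ is $\Wak \sL(E)$, where $E$ is its space of $\psi$-vectors. The $\fk$-module $E$ is simple, and determines the module.
\end{cor}

\subsection{Highest weights}

\subsubsection{} The real roots of $\lh$ are affine functions on $\fs_{\mathbb{R}}$, whose values at $h$ are the degrees after regrading by $h$. Choose an alcove whose closure contains the origin. It determines Verma modules $M(\nu)$ and simple modules $L(\nu)$ for $\lh$, for $\nu \in \fs^*$.

By a \emph{Fock module} we mean a simple module $\Phi$ for the $\beta\gamma$-systems which is generated by a vacuum vector. Then $\Wak(\Phi \otimes L(\nu))$ is simple, and we set
\[
I_\psi(\nu) := \Ann \Wak(\Phi \otimes L(\nu)).
\]
This does not depend on $\Phi$, by Section \ref{sss:fam}, nor on the realizations, by Corollary \ref{c:simple}.

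\begin{lem}\label{l:regrade} Regrading by a rational point $h$ of the closed alcove does not change $I_\psi(\nu)$, if we transport $L(\nu)$ along the regrading of $\lh$.
\end{lem}

\begin{proof} Along the segment from $0$ to $h$, the subalgebras $\fk^+$ and $\fk$ change at finitely many rational points. So we may assume that $\fk^+ \subset \fk^+_h \subset \fk_h \subset \fk$, where the subscript refers to the new grading.

Regrading of $\cF_\psi$-modules is the twist by the current $b_h + J(h)$, in the sense of \cite{Li}. It is therefore compatible with regrading of the currents $b_y + J(y)$, which have level $\kappa$. Choose a Fock module $\Phi$ for the new grading. It is also one for the old grading. Let $E$ be the space of vacuum vectors in $\Phi \otimes L(\nu)$ for the new grading. These are vacuum vectors for the old one as well. So by \eqref{e:top}, both versions of $\Wak(\Phi \otimes L(\nu))$ contain $E$, with the same action of $\fk_h$. They are isomorphic by Corollary \ref{c:simple}.
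\end{proof}

\subsubsection{} Let $I$ be an annihilator ideal, and put
\[
\cV(I) = \{\nu \in \fs^* : I \subset I_\psi(\nu)\}.
\]
This is Zariski closed. Indeed, as in Section \ref{sss:top}, it is defined by the vanishing of matrix coefficients of the family $\Phi \otimes M(\nu)$, and these are polynomial in $\nu$.

\begin{lem}\label{l:chi} If $\chi$ is a $\theta$-invariant character of $\fl$, then $I_\psi(\nu + \chi) = I_\psi(\nu)$.
\end{lem}

\begin{proof} Let $h \in \fs$ be a cocharacter of $G$ which is central in $\fl$. It lies in the closed alcove, and regrading by $h$ is conjugation by an element of the loop group. By Lemmas \ref{l:pres} and \ref{l:regrade}, the claim holds for $\chi = \kappa_\fl(h,-)$. These characters are Zariski dense, since $\kappa_\fl$ is nondegenerate on the center. Hence $I_\psi(\nu) \subset I_\psi(\nu+\chi)$ for all $\nu$ and $\chi$, and equality follows.
\end{proof}

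\subsubsection{} We may therefore regard $\cV(I)$ as a set of weights for the semisimple part of $\lh$. This is a product of affine Kac--Moody algebras, possibly twisted. Their levels are noncritical, and are positive exactly when $\kappa$ is.

Let $W$ be the product of their Weyl groups. We take characters with respect to $\fs$ and $L_0$, and let $W$ act by $w \cdot \ch M(\nu) = \ch M(w \cdot \nu)$. Call a set $\cV$ of weights \emph{stable} if, for $\nu \in \cV$ and $w \in W$, the expansion of $w \cdot \ch L(\nu)$ in simple characters involves only weights in $\cV$.

\begin{lem}\label{l:stable} The set $\cV(I)$ is stable.
\end{lem}

\begin{proof} It suffices to treat a simple reflection $w$, for which we use the twisting functor. By Lemma \ref{l:regrade} we may regrade to a general point of the corresponding wall. Then $\fl_0$ has semisimple rank one, with root vectors $e$ and $f$.

Consider the localization map $L(\nu) \to L(\nu)[f^{-1}]$. Twist its kernel and cokernel by the lift $\exp(e)\exp(-f)\exp(e)$ of $w$, to get modules $N_1$ and $N_0$. Each eigenspace of $L_0$ in $L(\nu)$ lies in category $\mathcal{O}$ for $\fl_0$. So by the case of $\mathfrak{sl}_2$, the modules $N_0$ and $N_1$ lie in category $\mathcal{O}$ for $\lh$, and
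\[
\ch N_0 - \ch N_1 = w \cdot \ch L(\nu).
\]
It remains to see that if $u$ kills $\Wak(\Phi \otimes L(\nu))$, then it kills $\Wak(\Phi \otimes N_j)$.

Fix $d$. The right $Z$-module $\sM(Z)_{\leqslant d}$ is finitely generated, so $u$ acts on it by a finite sum $u_d$ of products of modes of the generators of $\cF_\psi$. The same element $u_d$ then gives the action in degrees $\leqslant d$ on every graded subquotient of every $\sM(E)$. The operators $\ad e$ and $\ad f$ are locally nilpotent on such sums, and preserve the property of killing a module in degrees $\leqslant d$. Hence this property passes to the localization at $f$, and to twists by $\exp(e)$ and $\exp(-f)$.
\end{proof}

\subsection{Cells}

\subsubsection{} We recall the theorem of Kashiwara--Tanisaki \cite{KT}. Let $W(\nu)$ be the integral Weyl group of $\nu$. If $\kappa$ is not positive, then $\ch L(\nu)$ is a finite combination of Verma characters. If $\kappa$ is positive, then $W(\nu) \cdot \nu$ contains a dominant weight $\nu_0$. For $w \in W(\nu_0)$ longest in its coset modulo the stabilizer of $\nu_0$, one has
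\begin{equation}\label{e:kt}
\ch L(w \cdot \nu_0) = D_w \cdot \ch M(\nu_0), \qquad D_w = \sum_{y \geqslant w} (-1)^{\ell(y) - \ell(w)} Q_{w,y}(1)\, y,
\end{equation}
where $Q_{w,y}$ are the inverse Kazhdan--Lusztig polynomials of $W(\nu_0)$.

\begin{pro}\label{p:cells} Call two weights equivalent if they lie in the same closed stable sets. There are finitely many equivalence classes.
\end{pro}

\begin{proof} Suppose first that $\kappa$ is not positive, and let $\nu$ lie in a closed stable set $\cV$. Let $\nu_1, \ldots, \nu_n$ be the weights of the Verma characters in $\ch L(\nu)$. For each translation $t \in W$, a maximal element among the $t \cdot \nu_j$ lies in $\cV$. So finitely many translates of $\cV$ cover a Zariski dense lattice. Hence $\cV$ is everything, and there is one class.

Now let $\kappa$ be positive. If $x \in W$ sends the positive integral roots of $\nu$ to positive roots, then \eqref{e:kt} gives
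\begin{equation}\label{e:move}
x \cdot \ch L(\nu) = \ch L(x \cdot \nu).
\end{equation}
In this case $\nu$ is equivalent to $x \cdot \nu$.

Consider the hyperplanes on which a real coroot takes an integral value. As the level is rational, they form a locally finite periodic arrangement, with finitely many flats modulo $W$. Let $A$ be the smallest flat containing $\nu$. The translations in $W$ parallel to $A$ fix the integral roots of $\nu$, and their orbit is Zariski dense in $A$. By \eqref{e:move}, a closed stable set containing $\nu$ contains $A$. So weights with the same flat are equivalent, and it is enough to treat a single $W$-orbit. Every coset of $W(\nu)$ in $W$ contains an element $x$ as above. So it is enough to treat a single orbit $W(\nu_0) \cdot \nu_0$.

The $D_w$ are dual to the Kazhdan--Lusztig basis $C'_w$ of the group algebra. So, for a simple reflection $x$ of $W(\nu_0)$, the coefficient of $D_y$ in $xD_w$ is the coefficient of $C'_w$ in $xC'_y$. These coefficients generate the left preorder. If $y$ is not longest in its coset, then $D_y \cdot \ch M(\nu_0) = 0$, and being longest in one's coset is constant on left cells \cite{KL}. It follows that if $w$ and $y$ are longest in their cosets and lie in one left cell, then $w \cdot \nu_0$ and $y \cdot \nu_0$ are equivalent. Finally, $W(\nu_0)$ is a product of affine Weyl groups, and so has finitely many left cells by Lusztig \cite{Lu}.
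\end{proof}

\begin{theo}\label{t:fixed} The set of ideals $I_\psi(\nu)$ is finite. It equals $\Prim(\psi)$, and is unchanged by regrading. If $E$ is a $Z$-module with semiprime annihilator, then $\Ann \Wak \sL(E)$ is an intersection of members of this set.
\end{theo}

\begin{proof} Equivalent weights give the same ideal, by Lemma \ref{l:stable}. So the set is finite.

The ideals of $Z$ come from ideals of $U(\fl_0)$. A semiprime ideal of $U(\fl_0)$ is an intersection of primitive ideals \cite{Dix}, and these are annihilators of simple highest weight modules \cite{Du}. With Section \ref{sss:top}, this gives the last assertion.

An annihilator of a simple module which is a finite intersection of ideals equals one of them. So Corollary \ref{c:simple} shows that our set is $\Prim(\psi)$. In particular it does not depend on the choice of alcove. By Lemma \ref{l:regrade} it is constant on each closed alcove, and hence constant.
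\end{proof}

\section{Existence of types}\label{s:exist}

In this section we fix a primitive ideal $I$ of the complex algebra $\Uk$, and find a type from which it arises.

\subsection{Adjoining eigenvectors}

\subsubsection{} Let $K$ be a finitely generated extension of $\CC$. A \emph{differential module} over $K$ is a $\gk$-module over $K$ with a flat connection relative to $K/\CC$, which commutes with the complex Lie algebra $\gk$. Let $\mathcal{S}$ be the class of simple differential modules, over all such $K$, whose annihilator in $\Uk$ is $I$. It is nonempty, as one sees by taking $K = \CC$.

\begin{lem}\label{l:diff} Let $Q \in \mathcal{S}$. As a $\gk$-module over $K$, it is recurrent, and each nonzero submodule has annihilator $I$ in $\Uk$. If $K'/K$ is a finite Galois extension, then $Q \otimes_K K'$ is a finite direct sum of members of $\mathcal{S}$.
\end{lem}

\begin{proof} Let $Q_1$ be a nonzero submodule, and $D_1, \ldots, D_n$ a basis of the derivations of $K/\CC$. Put $Q_0 = 0$ and $Q_{j+1} = Q_j + \sum D_iQ_j$. These submodules exhaust $Q$, and the $D_i$ induce a surjection of modules from $(Q_j/Q_{j-1})^{\oplus n}$ onto $Q_{j+1}/Q_j$. As the $D_i$ commute with $\Uk$, the first two assertions follow.

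By Galois descent, $Q \otimes_K K'$ has no nontrivial Galois-stable differential submodule. It is finitely generated, and so has a maximal differential submodule, whose conjugates intersect in zero. Hence it is a sum of conjugate simple differential modules. These have the same annihilator in $\Uk$.
\end{proof}

\begin{lem}\label{l:eigen} Let $Q \in \mathcal{S}$, fix a presentation over $K$, and let $x \in \fg_{>0}$. Let $\fa \subset \gt$ be a subspace, stable under $\ad x$, which kills a nonzero vector $v \in Q$. Then some $Q' \in \mathcal{S}$, over an extension of $K$, contains an eigenvector of $x$ killed by $\fa$.
\end{lem}

\begin{proof} If $K[x]v$ is finite dimensional, pass to a finite extension and use Lemma \ref{l:diff}. So suppose it is not.

Let $a$ be an element of $\gt$ or a derivation of $K$. Then $(\ad x)^j a$ tends to zero. It follows that the $K[x]$-torsion in $Q$ is a differential submodule, and hence vanishes. Put $K' = K(t)$ and $\xi = x - t$. The action on $Q_{K'}$ extends to $Q_{K'}[\xi^{-1}]$ by the rule
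\[
a\, \xi^n w = \sum_{j \geqslant 0} \binom{n}{j} \xi^{n-j}\, (-\ad \xi)^j(a)\, w, \qquad n \in \ZZ.
\]
The sum is finite, and the required identities are polynomial in $n$ and hold for $n \geqslant 0$. The result is a smooth differential module, and the same formula holds for $a \in \Uk$. Put
\[
Q' = Q_{K'}[\xi^{-1}]/Q_{K'}.
\]
The kernel of $\xi$ in $Q'$ is $K(x) \otimes_{K[x]} Q$, with $t$ acting as $x$. So $w \mapsto \xi^{-1}w$ embeds $Q$ in $Q'$. The vector $\xi^{-1}v$ has eigenvalue $t$, and is killed by $\fa$.

We show that $Q'$ is simple. A nonzero differential submodule $Q''$ meets the kernel of $\xi$, and so contains $\xi^{-1}w$ for some nonzero $w \in Q$. Applying $d/dt$, it contains $\xi^{-j}w$ for all $j$. For $a$ as at the start of the proof, it then contains
\begin{equation}\label{e:commute}
\xi^{-1}aw = \sum_{j \geqslant 0} (-\ad x)^j(a)\, \xi^{-j-1}w.
\end{equation}
As $Q$ is simple, $Q''$ contains $\xi^{-j}Q$ for all $j$, and so equals $Q'$.

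The formula for the action shows that $I$ kills $Q'$. Conversely, if $a \in \Uk$ kills $Q'$, then so does $(\ad x)^j a$, and \eqref{e:commute} shows that $a$ kills $Q$. Thus $Q' \in \mathcal{S}$.
\end{proof}

\subsubsection{}\label{sss:occurs} Let $\fa \subset \fg_{>0}$ be a subalgebra of finite codimension, with a character $\chi$. Say that $(\fa,\chi)$ \emph{occurs} if, after extending scalars and choosing a presentation, some member of $\mathcal{S}$ has an eigenvector for it. This property is preserved by regrading and by automorphisms coming from the loop group. By repeated use of Lemma \ref{l:eigen}, it also has the following extension property.

\smallskip
\noindent $(*)$ \emph{If $(\fa,\chi)$ occurs, $\fa \subset \fa' \subset \fg_{>0}$, and $[\fa',\fa'] \subset \ker \chi$, then $(\fa',\chi')$ occurs for some extension $\chi'$ of $\chi$.}

\subsection{The construction of a type}

\begin{theo}\label{t:exist} Some member of $\mathcal{S}$ contains a type.
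\end{theo}

\begin{proof} We use finite extensions of $K$ freely. For a type $\psi$ and $0 \leqslant c < r_p$, put
\[
\fk^+(c) = \fl_{>c} + \sum_i \fq^i_{>r_i/2}.
\]
By smoothness, $(\fk^+(c),\psi)$ occurs for the type with $p = 0$ and large $c$, where we put $r_0 = \infty$. Suppose in general that it occurs. We show that we can either take $c = 0$, or add a step to $\psi$.

\emph{Step 1.} Consider all regradings by $h \in \fs_{\mathbb{R}}$. The subalgebra $\fk^+(c)$ depends on $(h,c)$ through strict inequalities, which define a locally finite rational arrangement. So the set of $(h,c)$ for which it occurs is a closed union of cells. It is periodic in $h$ under the cocharacter lattice. Hence $c$ attains its minimum at a rational point. Regrade so that this point has $h = 0$. If $c = 0$ we are done, so suppose $c > 0$.

\emph{Step 2.} By $(*)$, we may enlarge the subalgebra by $\fl_c$, on which the character is some $Y \in \fl_c^* \simeq \fl_{-c}$. Its Jordan components $Y_s$ and $Y_n$ lie in $\fl_{-c}$. The graded Jacobson--Morozov theorem, applied in the centralizer of $Y_s$, gives $h \in \fl_0$ with $[h,Y_s] = 0$ and $[h,Y_n] = 2Y_n$. After conjugation by the group of $\fl_0$, we may assume $h \in \fs$.

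Next we adjoin, for each $i$ in turn, the subspace $\fn \subset \fq^i_{r_i/2}$ of positive $h$-weight. It is isotropic, so $(*)$ applies. We may moreover make the new character vanish on $\fn$. Indeed, on $\fn$ it equals $X_i([a,-])$ for some $a \in \fq^i_{r_i/2}$. Writing $(\fa,\chi)$ for the pair before adjoining $\fn$, we have
\begin{equation}\label{e:conj}
[a,\fn] \subset \fa, \qquad [a,\fa] \subset \ker\chi.
\end{equation}
So conjugation by $\exp(\pm a)$ has the desired effect.

Now regrade by a small positive multiple of $h$. The functional $Y_n$ is supported in $h$-weight $-2$. So in the new grading the subalgebra
\[
\fl_{\geqslant c} + \sum_i \fq^i_{>r_i/2}
\]
occurs with the character $\psi + Y_s$. If $Y_s = 0$, this contradicts the minimality of $c$.

\emph{Step 3.} Add a step to $\psi$, with $r_{p+1} = c$, $X_{p+1} = Y_s$, and $\fl^{p+1}$ the centralizer of $Y_s$ in $\fl^p$. Adjoin the spaces $\fn = \fq^{p+1}_j$ for $c > j > c/2$, in decreasing order of $j$. Each time $(*)$ applies. The character on $\fn$ is removed as in Step 2, by an element $a \in \fq^{p+1}_{c-j}$, which again satisfies \eqref{e:conj}. Hence for the longer type, $\fk^+(c')$ occurs for $c'$ slightly smaller than $c$.

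Finally, some basic invariant polynomial of $\fg$, of degree $d$ say, is nonzero on $Y_s$. Since $\theta$ is inner, $dc \in \ZZ$. So the slopes decrease in a fixed discrete set of positive numbers, and the process stops.
\end{proof}

\section{Annihilators II: varying the type}\label{s:vary}

We show that $I_\psi(\nu)$ does not depend on the characters $X_i$, and that a large slope can be lowered by two. Throughout we modify a single step $i$ of the type. We write $\fm = \fl^{i-1}$ and $\cF = \cA_i \otimes V(\fl^i)$, and let $\fz$ be the center of $\fl^i$.

\subsection{Derivations}

\subsubsection{} Let $R$ be as in Section \ref{sss:deg}, with completion $\widehat{R}$. There are three evident kinds of derivations of $\hF_R$. An element $H$ gives the inner derivation $H_{(0)}$. An element $e \in \fz^* \otimes \widehat{R}$ gives a shift $b_y \mapsto e(y)$. An element $M \in \mathfrak{so}(\fz) \otimes \widehat{R}$ with $\partial M = 0$ gives a rotation of the central currents.

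\begin{lem}\label{l:der} There is a constant $C$, depending only on $\cF$, $\sigma$ and $c$, with the following property. Every derivation $D$ of $\hF_R$ of degree $\geqslant \delta$ is a sum of derivations of these three kinds, where $H$, $e$ and $M$ have degree at least $\delta - C$.
\end{lem}

\begin{proof} The operator $T$ is injective in positive weight on the associated graded of $\cF$ for the number of currents. So we may write $\cF = k \oplus \bigoplus_{n > 0} k[T] \otimes P_n$, with $P_n$ of weight $n$, compatibly with that filtration. Let $\mathfrak{h}$ be the quotient of $\hF_R$ by the closure of $\widehat{R} + (T + \partial)\hF_R$. It is a Lie algebra under the $0$-th product, and it acts on $\hF_R$. Replacing $T$ by $-\partial$ identifies $\mathfrak{h}$ with the completed sum of the $P_n \otimes R$, and this replacement does not lower degrees.

Let $\omega$ be the conformal vector. For $H \in P_n \otimes R$ we have, in $\mathfrak{h}$,
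\[
[H,\omega] = \partial H, \qquad [H, z\omega] = z\,\partial H + (1-n)H.
\]
Let $c_0$ and $c_1$ be the classes of $D\omega$ and $D(z\omega)$. Applying $D$ to the relation $[z\omega,\omega] = \omega$ gives, in weight $n$,
\[
\partial(c_1 - zc_0) = (1-n)c_0.
\]
Let $H$ be $(c_1 - zc_0)/(1-n)$ in each weight $n \neq 1$, and zero in weight one. Then $D' = D - H_{(0)}$ sends the classes of $\omega$ and $z\omega$ to classes of weight one. The operators attached to such classes do not raise conformal weight. Since $L_0 = (z\omega)_{(0)} - z\,\omega_{(0)}$, the commutator $[D',L_0]$ does not raise weight, and hence neither does $D'$.

So $D'$ sends the $\phi_q$ to affine linear combinations of themselves, with symplectic linear part. After subtracting the inner derivation of a quadratic and a linear element, it kills $\cA_i$. It then preserves the commutant of $\cA_i$, and acts on the currents by a derivation of $\fl^i \otimes \widehat{R}$ plus a shift. After subtracting the inner derivation of a current, it kills $[\fl^i,\fl^i]$, and acts on $\fz$ by a matrix $M$ and a shift. The operator product of the central currents forces $M$ to be skew and $\partial M = 0$. Each of these steps lowers degrees by a bounded amount.
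\end{proof}

\subsection{Rigidity}

\subsubsection{} The steps after the $i$-th turn $L(\nu)$ into a simple $\lh^i$-module, which we denote by $N(\nu)$. By Corollary \ref{c:simple}, shifting its zero modes by a character $\chi$ of $\fz_0$ gives $N(\nu + \chi)$.

Let $\cC$ be the category of subquotients of $\widehat{\fm}$-modules generated by vectors killed by $\fm_{>r_i}$. Tensoring with Fock modules and applying the steps before the $i$-th, with $c_{i-1} = r_i$, gives a functor $\Out$ from $\cC$ to $\gt$-modules.

\begin{lem}\label{l:rigid} Let $B$ be a finitely generated domain, $R = B\lp s\rp$, and $\pi: V(\fm)_R \to \hF_R$ an equivariant homomorphism. Suppose that its closed and generic fibres are close to models, and that $\deg \pi(x) \geqslant -r_i - 1$ for $x \in \fm$. Let $\Phi$ be an $\cA_i$-module such that $\Phi \otimes N(\nu)$ is generated by a $0$-bounded vector.

If at a closed point $t$ the ideal $\Ann \Out \pi_t^*(\Phi \otimes N(\nu+\chi))$ is independent of $\chi$, then it equals the annihilator of the whole family $\Out \pi^*(\Phi \otimes N(\nu) \otimes B)$.
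\end{lem}

\begin{proof} Each fibre is generated by the $0$-bounded vector, which is killed by $\fm_{>r_i}$. The same holds if $\chi$ varies, and the family over $B$ embeds in its generic fibre. So all these modules lie in $\cC$. By Section \ref{sss:fam}, it suffices to show that the stated ideal kills the family over each Artinian quotient $B_n$ of $B$ at $t$.

Over $B_n$ we have $\pi = g \circ \pi_t$, for an equivariant automorphism $g$ which is trivial modulo the maximal ideal. Indeed, define $g$ on PBW monomials as in Lemma \ref{l:descent}. It lowers degrees by a bounded amount, since the difference between $\pi$ and $\pi_t$ is nilpotent. Apply Lemma \ref{l:der} order by order in the maximal ideal, and average over $\Gamma$. This writes $g$ as a product of automorphisms $\exp(H_{(0)})$, with $H$ invariant and with nilpotent coefficients, followed on the right by an automorphism $g'$ which only shifts and rotates the central currents.

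On a bounded module, $\exp(H_{(0)})$ is implemented by the exponential of the residue of $Y(H,z)$. So twisting by $g$ gives the same module as twisting by $g'$, up to isomorphism.

The module $N(\nu)$ is the tensor product of a simple module for the Heisenberg algebra of $\fz$, generated by an eigenvector of the nonnegative modes, and a module for the semisimple part. Twisting by $g'$ gives a flat deformation of the first factor. By the Stone--von Neumann theorem, such a deformation is determined by the action of the zero modes. Hence the family over $B_n$ is a base change of the family $\pi_t^*(\Phi \otimes N(\nu+\chi))$ over the space of characters $\chi$. The ideal kills $\Out$ of the latter, since it kills all its closed fibres.
\end{proof}

\begin{pro}\label{p:X} The ideal $I_\psi(\nu)$ does not depend on the characters $X_i$. It is unchanged by inserting or deleting central steps.
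\end{pro}

\begin{proof} The possible values $X$ of $X_i$ form an open subset of a vector space. Fix one of them, $X'$. On the weight space of a weight $a$ of $\fz$ in $\fq^i$, the two symplectic forms differ by the function $a(X)/a(X')$. This function is the same for $a$, $-a$ and $\theta a$. Adjoin square roots of these functions to the coordinate ring, to get a domain $B$. Over $B$, the algebra $\cA_i$ with its $\Gamma$-action is constant.

Choose a realization over $B$ as in Section \ref{sss:real}. By Lemma \ref{l:chi}, we may apply Lemma \ref{l:rigid} at every closed point. This proves the first assertion. For a central step we may take $X_i = 0$, and the step then has no effect.
\end{proof}

\subsection{Turning points}

\begin{theo}\label{t:turn} Fix $\theta$, the Levi subalgebras, a noncentral step $i$, and the slopes $r_{i+1}, \ldots, r_p$. If $r_i$ is large enough in terms of these data, then replacing $r_i$ by $r_i - 2$ does not change $I_\psi(\nu)$.
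\end{theo}

Write $r = r_i$. There are finitely many possibilities for $r$ modulo $2$, so we may fix its class, and with it the action of $\Gamma$ on $\cA_i$. By Proposition \ref{p:X} we may also fix $X = X_i$. The proof takes up the rest of this section.

\subsubsection{} Let $\epsilon$ be a $\Gamma$-invariant variable with $\partial\epsilon = 0$. Put
\[
\eta = \epsilon/s, \qquad \Delta = 1 - \eta^m, \qquad R = k[s^{\pm 1}, \eta, \Delta^{-1}], \qquad \lambda = z^{-(r-1)/2}\Delta.
\]
At $\epsilon = 0$, this is the function $\lambda$ for the slope $r-2$. At $\epsilon = 1$, it is the one for the slope $r$ and the unit $u = z-1$.

The ring $R$ has a basis consisting of the elements $s^j\eta^n$ with $n \geqslant 0$, and $s^j(\eta - \zeta)^{-n}$ with $n \geqslant 1$ and $\zeta^m = 1$. Give each of these the degree $(j-n)/m$. This defines a filtration as in Section \ref{sss:deg}, for any $\sigma \geqslant 2$. Specializing $\epsilon$ to an element of a field $K \supset k$ gives a map $R \to K\lp s\rp$ which does not lower degrees.

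Call an element of $R$ or $\widehat{R}$ \emph{regular} if it has no pole at $\eta = 1$, and similarly for elements of $\hF_R$. Solutions of $\partial f = 0$ are regular. As $\Gamma$ permutes the roots of $\Delta$ simply transitively, we have the following, for $f$ with coefficients in any representation of $\Gamma$.
\begin{enumerate}
\item[(a)] Let $f_1$ be the sum of the $\Gamma$-translates of the polar part of $f$ at $\eta = 1$. Then $f_1$ is invariant, $f - f_1$ is regular, and $\deg f_1 \geqslant \deg f$.
\item[(b)] An element of $R$ can be approximated to any order at $\eta = 1$ by elements of $R^\Gamma$.
\item[(c)] If $f$ is regular and invariant, its coefficients lie in $k[\epsilon]\lp s\rp$.
\end{enumerate}

\subsubsection{} We first remove the pole of $\pi^{\on{FF}}$ by a linear change of fields.

\begin{lem}\label{l:frame} There is an equivariant automorphism $\alpha$ of $\cF_R$, independent of $r$, such that $\alpha\pi^{\on{FF}}(x)$ is regular for all $x \in \fm$. It acts on the $\phi_q$ by a symplectic matrix, and shifts the central currents by combinations of the functions $z^{-1}(\eta-\zeta)^{-1}$.
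\end{lem}

\begin{proof} In the proof of Lemma \ref{l:ff}, poles enter only through the rescaling $\tau_\Delta$, and through the shift by a multiple of $\partial\Delta/\Delta$. We cancel the latter using (a).

For the former, write $\on{Sp}$ for the symplectic group of $\fq^i$. The generator of $\Gamma$ acts through a torus of $\on{Sp}$. So there is a cocharacter whose value $P$ at $s$ conjugates $\on{Sp}(R^\Gamma)$ into the group of equivariant matrices. The matrix $P^{-1}\tau_\Delta^{-1}P$ is a product of values of cocharacters at units, and hence a product of elements of root subgroups with parameters in $R$. By (b), replace these parameters by invariant ones which agree with them to high order at $\eta = 1$. If $P'$ is the new product, then $PP'P^{-1}$ is equivariant and $PP'P^{-1}\tau_\Delta$ is regular.
\end{proof}

\subsubsection{}\label{sss:constants} Put $c_i = r_{i+1} + 1$. Choose $\sigma \geqslant 2$ and $c \geqslant c_i$ so large that the following hold.
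\begin{enumerate}
\item[(i)] The map $\alpha\pi^0$ is a model for the $(\sigma,c)$-filtration. Its $x_i$ are the elements $y - \lambda^2X(y)$, and the combinations of the $\lambda^{-1}q$ which it sends to the $\phi_q$.
\item[(ii)] At $\epsilon = 0$ and $\epsilon = 1$, the map $\alpha^{-1}$ does not lower degrees, when its source has the $(\sigma,c)$-filtration and its target has the $(1,c_i)$-filtration.
\end{enumerate}
Both are finitely many inequalities on generators, and neither involves $r$. By Lemma \ref{l:ff}, the homomorphism $\alpha\pi^{\on{FF}}$ is $\delta$-close to this model, where $\delta$ tends to infinity with $r$. This is because $\deg \lambda^{-1}$ does so, while $\deg(\partial\lambda/\lambda)$ stays bounded.

\begin{lem}\label{l:glue} For large $r$, there is an equivariant homomorphism $\pi: V(\fm)_R \to \hF_R$ which sends $\fm$ to elements with coefficients in $k[\epsilon]\lp s\rp$. It is $\delta'$-close to $\alpha\pi^0$, where $\delta'$ tends to infinity with $r$.
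\end{lem}

\begin{proof} By Lemma \ref{l:descent}, there is an automorphism $g$, with $g - 1$ of degree $\geqslant \delta$, such that $g\alpha\pi^{\on{FF}}$ is equivariant. We factor $g$ as in Cartan's lemma on holomorphic matrices.

Decompose $\log g$ by Lemma \ref{l:der}, and apply (a) to $H$ and $e$. This gives $\log g = D_1 + D_2$, where $D_1$ is equivariant and $D_2$ preserves regular elements. After enlarging $C$, both have degree $\geqslant \delta - C$. Hence
\[
g = \exp(D_1)\, g' \exp(D_2),
\]
where $g' - 1$ has degree $\geqslant 2(\delta - C)$. If $\delta > 2C$, we may repeat this indefinitely, and the degrees tend to infinity. In the limit $g = g_1g_2$, where $g_1$ is equivariant, $g_2$ preserves regular elements, and both differ from the identity in degree $\geqslant \delta - C$. Put
\[
\pi = g_1^{-1} \circ (g\alpha\pi^{\on{FF}}) = g_2 \circ (\alpha\pi^{\on{FF}}).
\]
The first expression shows that $\pi$ is equivariant, and the second that $\pi(\fm)$ is regular. We conclude by (c).
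\end{proof}

\begin{proof}[Proof of Theorem \ref{t:turn}] Regard $\pi$ as a family over $B = k[\epsilon]$. Its fibres are close to the specializations of $\alpha\pi^0$. For large $r$, we have $\deg\pi(x) \geqslant -r-1$ for $x \in \fm$, the lowest term being $\lambda^2X$.

Let $n = (\sigma - 1)/2$. Let $\Phi_n$ be the $\cA_i$-module generated by one vector, subject to the relations that $\phi_j$ kills it for $j > n$. It is a free right module for the Weyl algebra of the modes with $|j| \leqslant n$, and every quotient is obtained by tensoring it with a module for that algebra. By Lemma \ref{l:bounded}, $\Phi_n \otimes N(\nu)$ is generated by a $0$-bounded vector.

Let $t$ be $0$ or $1$. By (ii) and Lemma \ref{l:glue}, for large $r$ the homomorphism $\widetilde{\pi}_t = \alpha_t^{-1}\pi_t$ satisfies \eqref{e:real}. So it is a realization, of slope $r-2$ if $t = 0$, and of slope $r$ with $u = z-1$ if $t = 1$. We have
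\[
\pi_t^*(\Phi_n \otimes N(\nu)) = \widetilde{\pi}_t^*(\alpha_t^*\Phi_n \otimes \alpha_t^*N(\nu)).
\]
By (ii), the module $\alpha_t^*\Phi_n$ has a Fock module $\Phi$ as a quotient. The shift in $\alpha_t$ has at most a simple pole at $z = 0$. So it does not affect the positive modes, and $\alpha_t^*N(\nu) \simeq N(\nu + \chi_t)$ for some $\chi_t$, by Corollary \ref{c:simple}. Using Section \ref{sss:fam}, we obtain
\[
\Ann \Out \pi_t^*(\Phi_n \otimes N(\nu+\chi)) = \Ann \Out \widetilde{\pi}_t^*(\Phi \otimes N(\nu + \chi + \chi_t)).
\]
For $t = 0$, Lemma \ref{l:chi} identifies the right side with $I_{\psi'}(\nu)$, where $\psi'$ is the type with slope $r-2$. For $t = 1$, it is $I_\psi(\nu)$, by Remark \ref{r:unit}, Corollary \ref{c:simple}, Proposition \ref{p:X} and Lemma \ref{l:chi}. Neither depends on $\chi$. So by Lemma \ref{l:rigid}, both equal the annihilator of the family.
\end{proof}

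\section{The primitive spectrum}\label{s:proofs}

\subsection{Finiteness}

\subsubsection{} We now assemble the preceding sections.

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:list}] Part (1) of Theorem \ref{t:list} is contained in Theorem \ref{t:fixed}. For the rest, let $k$ be an algebraic closure of $\CC(t_1,t_2,\ldots)$, and let $I$ be a primitive ideal of $\Uk$.

By Theorem \ref{t:exist}, some $Q \in \mathcal{S}$ contains a type $\psi$. We may assume that its field of definition $K$ splits the data, and embed $K$ in $k$. Choose a nonzero $\psi$-vector $v$ for which the annihilator of $E = Zv$ is maximal, and hence prime. By Lemma \ref{l:diff} and Proposition \ref{p:graded}, the submodule generated by $v$ is $\Wak\sL(E)$, and its annihilator in $\Uk$ is $I$.

The annihilator of $E \otimes_K k$ is semiprime \cite{Dix}. By Theorem \ref{t:fixed}, $I$ is then a finite intersection of ideals $\Uk \cap I_\psi(\nu)$. As $I$ is primitive, it equals one of them.

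Next we normalize $\theta$. The centralizer $\mathfrak{t}$ of $\fs$ in $\fl$ is a Cartan subalgebra of $\fg$, with $\mathfrak{t}^\theta = \fs$; see \cite[Lemma 8.1]{Ka}. After conjugation it is a fixed Cartan subalgebra. Let $\mathbf{T}$ and $\mathbf{S}$ be the tori of the adjoint group corresponding to $\mathfrak{t}$ and $\fs$. Then $\theta$ lifts an element $w$ of the finite Weyl group. Fix once and for all a lift $n_w$ of finite order. Since $\mathbf{T} = (1-w)\mathbf{T} \cdot \mathbf{S}$, we may conjugate by $\mathbf{T}$ so that $\theta$ is $n_w$ times a torsion element of $\mathbf{S}$. After regrading, which is harmless by Theorem \ref{t:fixed}, we have $\theta = n_w$.

By Proposition \ref{p:X}, we may delete the central steps. The Levi subalgebras contain $\mathfrak{t}$, so there are finitely many possible chains. The slopes have denominator dividing the order of $n_w$. By Theorem \ref{t:turn}, we may lower $r_p$ into a bounded range, then $r_{p-1}$, and so on. For each of the finitely many resulting sequences of slopes, Proposition \ref{p:X} allows us to fix the characters $X_i$, and we take them over $\CC$. By Lemma \ref{l:pres}, finitely many presentations over $\CC$ suffice.

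Finally, the proof of Proposition \ref{p:cells} shows that every equivalence class of weights has a complex point. So $I$ is the annihilator of a complex ramified Wakimoto module, whose type belongs to a finite set. This proves Theorem \ref{t:list}, and hence Theorem \ref{t:main}.
\end{proof}

\subsection{Duflo's theorem for unramified types}

\subsubsection{} In the unramified case no completion is needed, and so the pole can be removed altogether.

\begin{proof}[Proof of Theorem \ref{t:duflo}] By Theorem \ref{t:fixed}, the annihilator is $I_\psi(\nu)$ for some $\nu$. As $\theta$ fixes the center of $\fl$, it lies in the corresponding Levi subgroup. So at every step $\pi^{\on{FF}}$ is already equivariant, and we may use it as the realization.

Thus $\Wak$ is pullback along the composite $\varpi: V(\fg) \to \cF_\psi$ of the homomorphisms \eqref{e:ff}, after a twist by rescalings of the $\beta\gamma$-systems and shifts of the central currents. Pullback along $\varpi$ is defined on all modules. The nonzero modes of the central currents generate a Weyl algebra, as do the modes of the $\beta\gamma$-systems. So by Section \ref{sss:fam} and Lemma \ref{l:chi},
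\[
I_\psi(\nu) = \Ann \varpi^*(\Phi \otimes L(\nu + \chi))
\]
for every character $\chi$ of $\fl$, where $\Phi$ is the usual highest weight $\beta\gamma$-module.

The functor $\varpi^*(\Phi \otimes -)$ is exact. It takes Verma characters to Verma characters, compatibly with the dot actions \cite[Section 6.3]{Fr}. For very general $\chi$, the integral real roots of $\gt$ for the resulting highest weight are exactly those of $\lh$. By \cite{KT}, the character of a simple highest weight module is given by a formula which depends only on the integral Weyl group and its action on the weight. So $\varpi^*(\Phi \otimes L(\nu+\chi))$ has the character of a simple highest weight module, and is therefore isomorphic to it.

For the last assertion, a vector killed by $z\fg[[z]]$ is a $\psi$-vector for the type with $\theta = 1$ and $p = 0$.
\end{proof}

\end{document}
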